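\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand\pa{\partial}
\newcommand\bbC{\mathbb C}
\newcommand\bbD{\mathbb D}
\newcommand\bbR{\mathbb R}
\newcommand\bbS{\mathbb S}
\newcommand\cC{\mathcal C}
\newcommand\cN{\mathcal N}
\newcommand\cY{\mathcal Y}
\newcommand\re{\operatorname{Re}}
\newcommand\la{\lessapprox}

\begin{document}
\title[Boundary rigidity of Lorentzian surfaces]
{On the boundary rigidity of Lorentzian surfaces with spacelike boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Lorentzian lens is a two-dimensional spacetime bounded by two spacelike
arcs with the same endpoints. By work of Andersson, Dahl and Howard, the time
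separations between boundary points determine its conformal class and its
area, provided that all timelike geodesics are maximizing. We show that they
determine the metric itself up to isometry, for every smooth lens. No
assumption is made on conjugate points, on the convexity of the boundary or on
the metric along the boundary. The main tool is a moment identity for
translates of the holomorphic disks associated to the geodesics of the metric.
\end{abstract}
\maketitle

\section*{Introduction}

The boundary rigidity problem asks whether a metric on a compact manifold can
be recovered from the distances between boundary points. For Riemannian
metrics, Michel \cite{Michel} conjectured that this is so for simple
manifolds, and Pestov and Uhlmann \cite{PU} proved it in dimension two. Very
recently, Stefanov \cite{Stefanov} obtained local boundary rigidity for smooth
Riemannian surfaces near a strictly convex boundary point, and deduced
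scattering rigidity for nontrapping surfaces with strictly convex boundary.

On a spacetime, the distance is replaced by the time separation, that is, the
largest proper time that can elapse between two events. The corresponding
problem was introduced by Andersson, Dahl and Howard \cite{ADH}. They
considered two compact Lorentzian surfaces with spacelike boundary and the
same boundary time separations. Assuming that timelike geodesics are
maximizing, they proved that the two surfaces are conformal and have the same
area, and they obtained an isometry in special cases, in particular flat ones.
To our knowledge, it has remained open whether the conformal map is an
isometry for general smooth metrics on a disk. Later results deal for instance
with analytic metrics \cite{LOY, YZ} or with stationary ones \cite{UYZ}, the
data being given on a timelike hypersurface.

We answer this question for all lenses, that is, for all disks bounded by a
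past and a future spacelike arc. We prove that \emph{two smooth lens metrics
with the same time separations between the two arcs differ by a diffeomorphism
fixing the boundary} (theorem~\ref{main} in \S\ref{br.0}). There is no
hypothesis on conjugate points, curvature or convexity, and it is enough to
know the time separations smaller than any given positive number. On an
annulus, the analogous statement is false (remark~\ref{annulus}).

Two features distinguish this problem from its Riemannian counterpart. First,
only timelike geodesics are observed. The linearized problem is therefore one
of limited angle tomography, and it is not elliptic. Second, no observed
geodesic is nearly tangent to the boundary, so the usual recovery of the
Taylor series of the metric at the boundary is not available. If one extends
the two metrics by a common exterior, one of them may be discontinuous, and
its geodesics are then refracted.

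We argue by contradiction. Write the two metrics as $g$ and $ng$. A nearly
null geodesic touches the support of $n-1$ at a single point, which reduces
the problem to a small triangle $T$. Let $m$ be the maximum of $|n-1|$ on $T$.
To each point of $T$ corresponds a holomorphic disk in $\bbC^2$ whose boundary
parametrizes the geodesics through that point. Along the spacelike sides of
$T$, Snell's law identifies the disks of the two metrics, except near two
branch points which lie within $O(\sqrt m)$ of the tangent direction. We
translate the disk of an interior point by $m^{1/4}$ so as to avoid these
branch points. The moments attached to the translated disk are holomorphic in
the translation and hence vanish. Undoing the translation costs an error which
is of higher order in $m$ for sufficiently many points of $T$. This leads to
an inequality $m\le Cm^{\theta}$ with $\theta>1$, which is absurd.

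The disks are those of the twistor construction of LeBrun and Mason \cite{LM},
which was brought into inverse problems by Bohr and Paternain \cite{BP}. For
Riemannian metrics, local maps to $\bbC^2$ of the kind we need are due to
Bohr, Monard and Paternain \cite{BMP}. Our moment identity is a variant of the
classical moment condition, see \cite{HL}, and closing a nonlinear estimate by
interpolation is a standard device, see \cite{CDS}. Comparing the geodesics
through a point for the two metrics is also a step in \cite{Stefanov}.
Fibrewise holomorphic extension and the reduction to an orbit with a single
bad point appear, for a linear problem, in \cite{TT}.

Section~\ref{pre.0} fixes the notation. In section~\ref{le.0}, we recover the
conformal class of a lens and study its nearly null geodesics.
Section~\ref{hd.0} is devoted to the holomorphic disks and their translates.
The theorem is formulated and proved in section~\ref{br.0}.

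\section{Preliminaries}\label{pre.0}

All metrics are smooth up to the boundary. We identify the $(x,t)$-plane with
$\bbC$ by $z=x+it$. We write $B_R$ for the open ball of radius $R$ about $0$,
$\bbD$ for the closed unit disk and $\bbS^1$ for its boundary.

The \textbf{direction} of a vector $\dot z\ne0$ is
$\zeta=\dot z/\dot{\bar z}\in\bbS^1$. Thus the vertical direction is $-1$. For
$dx^2-dt^2$, the null directions are $\pm i$ and the spacelike ones have
$\re\zeta>0$. Along a geodesic of any metric, $d\zeta/d\bar z=P(z,\zeta)$,
where $P$ is a cubic polynomial in $\zeta$ whose coefficients are linear
combinations of the Christoffel symbols. A function on $\bbC\times\bbS^1$ is
therefore constant along geodesics exactly when it is annihilated by
\begin{equation}\label{L}
 L_P=\pa_{\bar z}+\zeta\pa_z+P(z,\zeta)\pa_\zeta .
\end{equation}
We call such a function \textbf{invariant}. More generally, a
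\textbf{projective structure} is a cubic $P$ for which $L_P$ is a complex
multiple of a real vector field on $\bbC\times\bbS^1$. This is a real linear
condition on $P(z,\cdot)$. The case $P=0$ is that of straight lines.

We will work with objects depending on a parameter $\delta\to0$. The symbols
$o(\cdot)$, $O(\cdot)$ and $\lesssim$ refer to this limit and are uniform in
all other variables. Given numbers $m=m_\delta>0$ tending to $0$, we write
\[
 X\la Y\qquad\text{if}\qquad
 |X|\le C_\epsilon m^{-\epsilon}Y\quad\text{for every }\epsilon>0 .
\]

\begin{lemma}\label{interp}
Let $h=h_\delta$ be bounded in $\cC^\infty$ on a compact convex domain. If
$\|h\|_{\cC^0}\la m^\theta$ for some $\theta>0$, then
$\|h\|_{\cC^k}\la m^\theta$ for every $k$. For functions on $\bbS^1$, it is
enough to assume that $\|h\|_{H^{-2}}\la m^\theta$.
\end{lemma}
\begin{proof}
Take $N$ large in the interpolation inequality
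$\|h\|_{\cC^k}\le C\|h\|_{\cC^0}^{1-k/N}\|h\|_{\cC^N}^{k/N}$, or in its analog
for Sobolev norms.
\end{proof}

The lemma applies equally to images of a fixed domain under a family of
diffeomorphisms converging in $\cC^\infty$ to the identity.

\section{Lorentzian lenses and nearly null geodesics}\label{le.0}

Let $M$ be the surface with corners $\{0\le x\le1,\ |t|\le x(1-x)/2\}$, and
let $\pa_-M$ and $\pa_+M$ be its lower and upper sides, corners included.

\begin{definition}
A \textbf{lens metric} is a time-oriented Lorentzian metric $g$ on $M$ for
which both sides are spacelike and, away from the corners, future directed
vectors point inward along $\pa_-M$ and outward along $\pa_+M$. The
\textbf{time separation} $\tau_g(p,q)$ is the supremum of the lengths of the
future directed causal curves from $p$ to $q$, and is $0$ if there is none.
\end{definition}

In this section, $g$ and $g^*$ are lens metrics such that, for some
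$\tau_0>0$,
\begin{equation}\label{data}
 \min(\tau_g,\tau_0)=\min(\tau_{g^*},\tau_0)
 \quad\text{on }\pa_-M\times\pa_+M .
\end{equation}
The first lemma is essentially in \cite{ADH}.

\begin{lemma}\label{conf}
There are two diffeomorphisms from $M$ onto the same region
\[
 \{(u,v)\ :\ -1\le u\le0,\ -u\le v\le h(-u)\},
\]
where $h$ is an increasing diffeomorphism of $[0,1]$, which agree on $\pa M$
and carry $g$ and $g^*$ to $-\rho\,du\,dv$ and $-\rho^*du\,dv$ respectively.
Here $\rho,\rho^*>0$, and $u$ and $v$ increase towards the future.
\end{lemma}
\begin{proof}
Since $M$ is simply connected, $g$ has two null foliations. They are
transversal to both sides. By the Poincar\'e--Bendixson theorem, each leaf
runs from $\pa_-M$ to $\pa_+M$. Parametrize $\pa_-M$ by $[0,1]$, and let
$-u(q)$ and $v(q)$ be the parameters of the initial points of the two leaves
through $q$. Then $du\wedge dv\ne0$, and each function is strictly monotone on
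the level sets of the other. Hence $(u,v)$ is an embedding, and for one
ordering of the foliations it has the stated form. For $q\in\pa_+M$, the set
of $p\in\pa_-M$ with $\tau_g(p,q)>0$ is the interval $(-u(q),v(q))$. So the
same construction for $g^*$ gives the same functions on $\pa M$.
\end{proof}

From now on, we identify $M$ with this region. Thus $g^*=ng$ with
$n=\rho^*/\rho$, and we must show that $n=1$. Note that $n=1$ at each corner,
since $\tau_{g^*}/\tau_g\to\sqrt n$ for pairs of boundary points which tend to
the corner and lie on parallel timelike lines.

Extend $\rho$ and $\rho^*$ to positive smooth functions on $\bbR^2$ which are
constant outside a compact set. A causal curve joining two points of $M$ stays
in $M$. Both extensions are globally hyperbolic, so positive time separations
are attained by timelike geodesics \cite{BEE}. These are graphs $u=u(v)$ with
$u'>0$ and, in the case of $g$,
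\begin{equation}\label{geod}
 u''=u'\,(\pa_v\log\rho-u'\,\pa_u\log\rho).
\end{equation}
We consider them for $0\le v\le1$. There is a constant $A$ such that, for both
metrics,
\begin{equation}\label{slope}
 |(\log u')'|\le A-1\qquad\text{as long as }0<u'\le1 .
\end{equation}

\begin{lemma}\label{scat}
There exists $\kappa\in(0,1)$ with the following property. Let $\gamma$ be a
$g$-geodesic with $0<u'<\kappa$ joining $p\in\pa_-M$ to $q\in\pa_+M$,
$p\ne q$. Then there is a unique timelike $g^*$-geodesic $\gamma^*$ from $p$
to $q$. In proper time parametrizations, the covectors $g(\dot\gamma,\cdot)$
and $g^*(\dot\gamma^*,\cdot)$ agree on $T_p\pa M$ and on $T_q\pa M$.
\end{lemma}
\begin{proof}
By the mean value theorem and \eqref{slope}, every timelike geodesic of either
metric from $p$ to $q$ has $u'\le\kappa e^A$. By \eqref{geod}, the difference
$\phi$ of two such geodesics of one metric satisfies $\phi''=b\phi'+c\phi$
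with $|b|\le C$ and $|c|\le C\kappa$. So does any solution of the linearized
equation. If $\phi$ vanishes twice, then $\phi'$ vanishes somewhere, and
$\sup|\phi'|\le Ce^C\kappa\sup|\phi'|$. Hence $\phi=0$ if $\kappa$ is small.

For each metric, the geodesic from $p$ to $q$ is thus unique and depends
smoothly on $(p,q)$. Its length is the time separation, which is
$O(\sqrt\kappa)$ and so less than $\tau_0$ for small $\kappa$. By
\eqref{data}, the two lengths agree near $(p,q)$ on $\pa_-M\times\pa_+M$. The
first variation formula gives the result.
\end{proof}

\begin{lemma}\label{exposed}
Let $K\subset M$ be compact and non-empty. There is a $g$-geodesic $\gamma_0$
with $0<u'<\kappa$ which meets $K$ at exactly one point and has the rest of
$K$ on one side.
\end{lemma}
\begin{proof}
Let $\epsilon>0$, and let $u-\epsilon e^{Av}$ attain its minimum $c$ on $K$ at
$(u_0,v_0)$. Then $K\subset\{u\ge\psi(v)\}$ with $\psi=c+\epsilon e^{Av}$. Let
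$u(v)$ be the geodesic tangent to the graph of $\psi$ at $v_0$. For small
$\epsilon$, \eqref{slope} gives $0<u'<\kappa$ and $(\log(\psi'/u'))'\ge1$.
Hence $u<\psi$ for $v\ne v_0$.
\end{proof}

\section{Holomorphic disks and their translates}\label{hd.0}

For straight lines, the map
\[
 \beta_0(z,\zeta)=(\zeta,\ z-\zeta\bar z)\in\bbC^2
\]
is invariant for $|\zeta|=1$ and holomorphic in $\zeta$. We need such a map
for nearby projective structures. The construction combines a local choice of
Weyl connection, as in \cite{Mettler}, with the surjectivity argument of
\cite{PU}. Compare \cite{BMP}.

\begin{proposition}\label{disks}
There are $k$, $\eta>0$ and $C$ with the following property. To every smooth
projective structure $P$ on $\overline B_{20}$ with $\|P\|_{\cC^k}\le\eta$,
one can associate a map $\beta_P\in\cC^4(\overline B_{10}\times\bbD;\bbC^2)$
which is holomorphic in $\zeta$ and invariant for $|\zeta|=1$. It equals
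$\beta_0$ for $P=0$, and
\[
 \|\beta_P-\beta_{P'}\|_{\cC^4}\le C\|P-P'\|_{\cC^k}.
\]
\end{proposition}
\begin{proof}
Each object below depends on $P$ in a Lipschitz way with a finite loss of
derivatives, and $k$ is chosen to cover these losses. Multiply $P$ by a real
cutoff equal to $1$ on $B_{15}$ and extend it by $0$.

First solve $\pa_{\bar z}\mu+\mu\pa_z\mu=P(z,\mu)$ on $B_{15}$, with $\mu$
small. This is done by the contraction principle in H\"older spaces, using a
right inverse of $\pa_{\bar z}$ which gains one derivative. In the fibre
coordinate $\omega=(\zeta-\mu)/(1-\bar\mu\zeta)$,
\[
 \widetilde L:=(1+\bar\mu\omega)L_P
 =V+\omega\overline V+(p_0+p_1\omega+p_2\omega^2+p_3\omega^3)\pa_\omega,
 \qquad V=\pa_{\bar z}+\mu\pa_z .
\]
The equation for $\mu$ says that $p_0=0$. On $|\omega|=1$, the field
$\omega^{-1/2}\widetilde L$ is a multiple of a real field and has real
horizontal part, so it is real. This gives $p_3=-\bar p_0=0$.

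Now let $W=\sum W_j(z)\omega^j$ be invariant, with $W_{-1}=0$. Then
$\widetilde L\sum_{j\ge0}W_j\omega^j$ contains only non-negative powers of
$\omega$, and $\widetilde L\sum_{j\le-2}W_j\omega^j$ contains only negative
ones. Both therefore vanish, and $\sum_{j\ge0}W_j\omega^j$ is invariant and
holomorphic in the fibre. It remains to find such a $W$ over $B_{10}$ which
reduces to $\beta_0$ when $P=0$.

Each geodesic is straight at both ends. Let $W^0$ be the invariant function
which assigns to it the average of the values of $\beta_0$ on these two ends.
For $h$ supported in $\overline B_{12}$, let $Ih$ be the invariant function
obtained by integrating $h\omega^{-1}$ along geodesics with respect to
Euclidean arc length. Set $\cN_Ph=(Ih)_{-1}|_{B_{10}}$. Passing from geodesic
to Euclidean polar coordinates, we get
\[
 \cN_Ph(z)=\int_0^{2\pi}\!\!\int_{\bbR}
 A_P(z,\varrho,\theta)\,h(z+\varrho e^{i\theta})\,d\varrho\,d\theta .
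\]
For smooth amplitudes, such operators are pseudodifferential of order $-1$
\cite[Appendix B]{DPSU}, and their norm from $H^j$ to $H^{j+1}$ is bounded by
finitely many derivatives of the amplitude. So, for a fixed large $j$, the
operator $\cN_P$ is Lipschitz in $P$ for this norm.

The operator $\cN_0$ is a positive multiple of $(-\Delta)^{-1/2}$. By
ellipticity, its range in $H^{j+1}(B_{10})$ is closed. A distribution $f$
annihilating this range is supported in $\overline B_{10}$ and satisfies
$(-\Delta)^{-1/2}f=0$ on $B_{12}$. It is then smooth, with
$\int|\hat f(\xi)|^2|\xi|^{-1}d\xi=0$, so it vanishes. Thus $\cN_0$ has a
bounded right inverse $R$, and for small $\eta$ we can take
$W=W^0-IR(\cN_PR)^{-1}W^0_{-1}$.
\end{proof}

For the rest of this section, let $P=P_\delta\to0$ in $\cC^\infty$, assume
that \emph{the vertical lines are geodesics}, and write $\beta=\beta_P$. We
take $\delta$ small. Extend $\beta$ to all $\zeta\in\bbC$, not
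holomorphically, so that $\beta-\beta_0$ is $o(1)$ in $\cC^4$ and vanishes for
$|\zeta|\ge2$. The first component of $\beta(z,\cdot)$ is a diffeomorphism of
$\bbC$. Let $Z_z$ be its inverse and set $\Omega_z=Z_z^{-1}(\bbD)$. Define
$b_z$ by $\beta(z,Z_z(a))=(a,b_z(a))$. Then
\[
 Z_z(a)=a+o(1),\qquad b_z(a)=z-a\bar z+o(1)\qquad\text{in }\cC^4,
\]
and the holomorphic disk $D_z=\beta(z,\bbD)$ is the graph of $b_z$ over
$\Omega_z$.

Let $y\ne z$ be points of $B_7$ and put $e=y-z$. The function $b_y-b_z$ equals
$e-a\bar e+o(|e|)$ in $\cC^2$, so it has a unique zero
\[
 a_*=e/\bar e+o(1).
\]
Let $\zeta_0$ and $\zeta_0'$ be the directions at $z$ and at $y$ of the
geodesic joining these points. Since $\beta(z,\zeta_0)=\beta(y,\zeta_0')$, we
have
\[
 Z_z(a_*)=\zeta_0,\qquad Z_y(a_*)=\zeta_0',\qquad
 a_*\in\pa\Omega_y\cap\pa\Omega_z .
\]
We will also use the formula for the direction of a chord of a circle. For
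distinct $a_1,a_2\in\pa\Omega_y$, it gives
\begin{equation}\label{chord}
 (a_1-a_2)/(\bar a_1-\bar a_2)=-a_1a_2+o(1).
\end{equation}

For $z\in B_2$, $0<s\le2$ and a large constant $r$, consider the vector
\[
 c(z,s)=\beta(z-s,-1)-\beta(z,-1+s/r).
\]
The translate $D_z+c(z,s)$ passes through the point of $\bbC^2$ which
represents the vertical geodesic $x=\re z-s$.

\begin{lemma}\label{trans}
One can fix $r$ so that the following holds for small $\delta$. Let $y\in B_4$
and suppose that
\begin{equation}\label{meet}
 \beta(y,\zeta')=\beta(z,\zeta)+c(z,s)
\end{equation}
with $\zeta,\zeta'\in\bbD$. Then $y\ne z$, and:
\begin{itemize}
\item[(i)] $|\zeta|<1$;
\item[(ii)] if $|\zeta'|=1$, then $\zeta'=-1$ and $\re y=\re z-s$;
\item[(iii)] $\re y\le\re z-s$;
\item[(iv)] $|\zeta'-\xi|\gtrsim s+|\zeta_0'-\xi|$ for all $\xi\in\bbS^1$
with $|\xi+1|\ge1$.
\end{itemize}
Conversely, if $s\le1/10$, $y\in B_4$ and $\re y\le\re z-s$, then \eqref{meet}
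has a solution in $\bbD\times\bbD$.
\end{lemma}
\begin{proof}
The components of $c(z,s)$ are
\[
 c_1=-s/r+o(s),\qquad c_2=-2s+s\bar z/r+o(s).
\]
With $\zeta'=Z_y(a)$ and $\zeta=Z_z(a-c_1)$, equation \eqref{meet} reads
$\Lambda(y,a)=0$, where
\begin{equation}\label{Lambda}
 \Lambda(y,a):=b_y(a)-b_z(a-c_1)-c_2=e-a\bar e+2s+o(|e|+s).
\end{equation}
The estimate holds in $\cC^2$ with respect to $a$, for all $y\in B_7$. A zero
$a\in\Omega_y$ can only exist if $|e|\ge s/2$, and it is then non-degenerate.
At such a zero, $b_y(a)-b_z(a)=-2s+o(s)$, so that
\begin{equation}\label{shift}
 a-a_*=\frac{2s}{\bar e}\,(1+o(1)).
\end{equation}
In particular, the direction of $a-a_*$ is $a_*+o(1)$.

(i) Suppose that $a-c_1\in\pa\Omega_z$. The direction of $a-c_1-a_*$ is
$a_*+O(1/r)+o(1)$, so \eqref{chord} gives $a-c_1=-1+O(1/r)+o(1)$. Near $-1$,
the vector $c_1$ points out of $\Omega_z$. Hence $|Z_z(a)|^2\ge1+s/r$ if $r$
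is fixed large and $\delta$ is then small. The function $|Z_y|^2-|Z_z|^2$
vanishes at $a_*$ and has gradient $o(|e|)$. By \eqref{shift}, its value at
$a$ is $o(s)$. Thus $|Z_y(a)|>1$, a contradiction.

(ii) If $a\in\pa\Omega_y$, then \eqref{chord} and \eqref{shift} give
$\zeta'=-1+o(1)$. Slide $(y,\zeta')$ along its geodesic until $y=z+s\sigma$
with $\sigma$ real. This does not change $\beta(y,\zeta')$, and \eqref{Lambda}
gives $\sigma=-1+o(1)$. On a fixed neighborhood of $(-1,-1)$ in
$\bbR\times\bbS^1$, we have
\[
 s^{-1}\Lambda\bigl(z+s\sigma,Z_{z+s\sigma}^{-1}(\zeta')\bigr)
 =\sigma(1-\zeta')+2+o(1)\qquad\text{in }\cC^1 .
\]
The main term has a non-degenerate zero at $(-1,-1)$. The left side therefore
has at most one zero near that point, and it vanishes at $(-1,-1)$ by the
definition of $c(z,s)$. So the geodesic is the line $x=\re z-s$.

(iii) The set of $y\in B_4$ for which \eqref{meet} has a solution in
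$\bbD\times\bbD$ is closed. By (i), (ii) and non-degeneracy, it is open away
from the line $\re y=\re z-s$. It does not contain $z$, so it misses the
region to the right of this line.

For the converse, it is then enough to find one solution to the left of the
line. If $s\le1/10$ and $y=z-1$, then $a_*=1+o(1)$ and the zero of
$\Lambda(y,\cdot)$ is $a=a_*-2s+o(s)$. It satisfies $a\in\Omega_y$ and
$a-c_1\in\Omega_z$.

(iv) Let $a_1=Z_y^{-1}(\xi)$. If $|a-a_1|\le|a-a_*|/10$, then \eqref{chord},
applied to $a_1$ and $a_*$, gives $|a_1+1|<1/2$, which is false. So
$|a-a_1|\gtrsim|a-a_*|\gtrsim s$. By the triangle inequality, also
$|a-a_1|\gtrsim|a_*-a_1|$.
\end{proof}

We now come to the moments. Let $\Gamma\subset B_2$ be an oriented compact arc
made of two smooth pieces, let $z\in B_2$, and define
\[
 \Phi:\Gamma\times\bbD\times\bbD\to\bbC^2,\qquad
 \Phi(y,\zeta',\zeta)=\beta(y,\zeta')-\beta(z,\zeta).
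\]

\begin{lemma}\label{moment}
Let $G\subset\bbC^2$ be a connected open set which is not contained in the
image of $\Phi$, and let $\cY=\Phi^{-1}(G)$. Let $w$ be a continuous function
on $\cY$ which is $\cC^1$ over each piece of $\Gamma$ and holomorphic in
$(\zeta',\zeta)$. Suppose that $\pa\cY:=\cY\cap\pa(\Gamma\times\bbD\times\bbD)$
has a piecewise smooth orientation reversing involution which preserves
$\zeta$, $w$ and $\Phi$. Then
\[
 \int_{\cY}w\,d\zeta\wedge\Phi^*\varphi=0
\]
for every smooth $4$-form $\varphi$ with compact support in $G$.
\end{lemma}
\begin{proof}
The integral defines a distribution $F$ on $G$. Let $\chi$ be a compactly
supported $(2,1)$-form on $G$, so that $\bar\pa\chi=d\chi$. The four forms
$dw$, $d\zeta$, $d\Phi_1$ and $d\Phi_2$ are combinations of $d\zeta'$,
$d\zeta$ and the length element of $\Gamma$. Hence
$dw\wedge d\zeta\wedge\Phi^*\chi=0$. By Stokes' theorem,
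\[
 \langle F,\bar\pa\chi\rangle=-\int_{\pa\cY}w\,d\zeta\wedge\Phi^*\chi ,
\]
and this vanishes because of the involution. So $F$ is holomorphic on $G$. It
vanishes outside the compact image of $\Phi$, and therefore everywhere.
\end{proof}

\section{Boundary rigidity of lenses}\label{br.0}

We can now state our result.

\begin{theorem}\label{main}
Let $g$ and $g^*$ be two lens metrics on $M$. Suppose that
$\tau_g=\tau_{g^*}$ on $\pa_-M\times\pa_+M$, or only that \eqref{data} holds
for some $\tau_0>0$. Then there is an isometry from $(M,g)$ to $(M,g^*)$ which
is the identity on $\pa M$.
\end{theorem}

\begin{remark}\label{annulus}
The usual rearrangement of a surface of revolution shows that the disk cannot
be replaced by an annulus. For the metric $\rho(t)(dx^2-dt^2)$ on
$\bbS^1\times[0,1]$, the timelike geodesic of momentum $p$ has displacement
and length
\[
 \int_0^1\frac{p\,dt}{\sqrt{p^2+\rho}}\qquad\text{and}\qquad
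 \int_0^1\frac{\rho\,dt}{\sqrt{p^2+\rho}} .
\]
If $\rho-1$ is a bump function, translating it changes the isometry class but
not the boundary time separations.
\end{remark}

The theorem will follow from a local statement about triangles. Consider
metrics $g$ and $g^*=ng$ on $\overline B_{20}$ and functions $f_\pm$ on
$[0,1]$, all depending on $\delta$. Assume that
\begin{equation}\label{setup}
 g\to dx^2-dt^2,\qquad n\to1,\qquad f_\pm(x)\to\sigma_\pm x
 \qquad\text{in }\cC^\infty,
\end{equation}
where $-1<\sigma_-<\sigma_+<1$. Assume also that $f_\pm(0)=0$, that $n(0)=1$,
and that the vertical lines are $g$-geodesics. Let $\Gamma_\pm$ be the graphs
of $f_\pm$, orient the arc $\Gamma=\Gamma_-\cup\Gamma_+$, and set
\[
 T=\{0\le x\le1,\ f_-(x)\le t\le f_+(x)\},\qquad m=\max_T|n-1| .
\]

For $y\in\Gamma_\pm$, let $\xi_y$ be the tangent direction of $\Gamma_\pm$. We
can also describe a direction at $y$ by the ratio $k$ of its normal and
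tangential components in a $g$-orthonormal frame. This is a M\"obius function
of $\zeta$ which vanishes at $\xi_y$. Future directed unit timelike vectors
for $g$ and $g^*$, with ratios $k$ and $k^*$, have the same tangential
covector exactly when $k$ and $k^*$ have the same sign and
$(k^*)^2-1=n(k^2-1)$. This is \textbf{Snell's law},
\[
 k^*=k\sqrt{n+(1-n)k^{-2}} .
\]
The formula is holomorphic on the part $|k|>2\sqrt m$ of the Riemann sphere.
There, $k^*$ is real exactly when $k$ is, and each half-plane is preserved. In
the coordinate $\zeta$, it thus defines a map $S_y$ from
$\{\zeta\in\bbD:|\zeta-\xi_y|\ge C\sqrt m\}$ to $\bbD$. By the formula and
Cauchy's estimates,
\begin{equation}\label{snell}
 |S_y\zeta-\zeta|\lesssim\frac{m}{|\zeta-\xi_y|},\qquad
 |\pa_\zeta(S_y\zeta-\zeta)|\lesssim\frac{m}{|\zeta-\xi_y|^2}.
\end{equation}
The map $S_y$ preserves $\bbS^1$ and fixes the null directions $k=\pm1$. It is
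the identity when $n(y)=1$, in particular at the vertex.

\begin{proposition}\label{local}
In addition to the assumptions above, suppose that the following holds for
each $\delta$.
\begin{itemize}
\item[(H)] Let $x_1\in[0,1)$. If a $g$-geodesic close enough to the line
$x=x_1$ crosses $\Gamma_\pm$ at $y_\pm$ with directions $\zeta_\pm$, then
$(y_-,S_{y_-}\zeta_-)$ and $(y_+,S_{y_+}\zeta_+)$ are tangent to the same
$g^*$-geodesic.
\end{itemize}
Then $m=0$ for small $\delta$.
\end{proposition}

We prove this in three lemmas. Suppose that $m>0$ along a sequence
$\delta\to0$, and set
\[
 s=m^{1/4},\qquad \alpha_0=m^{1/8},\qquad \lambda=m^{1/64}.
\]
By lemma~\ref{interp}, all derivatives of $n-1$ are $\la m$ on $T$. Using an
extension operator which is bounded in every $\cC^k$ norm
\cite[Chapter VI]{Stein}, we change $n$ outside $T$ so that this holds on
$\overline B_{20}$. The $g^*$-geodesic issued from $(y_-,S_{y_-}\zeta_-)$ now
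stays within $\la m$ of the $g$-geodesic in (H). If $x_1\le1-\lambda$, it
therefore reaches $\Gamma_+$ without leaving $T$. So (H) remains true for
$x_1\le1-\lambda$. Let $\beta$ and $\beta^*$ be the maps given by
proposition~\ref{disks} for $g$ and $g^*$. Then
\begin{equation}\label{close}
 \|\beta^*-\beta\|_{\cC^4}\la m .
\end{equation}

Fix $z\in T$ at distance at least $\lambda$ from $\pa T$. For $y\in\Gamma$,
let $\zeta_0(y)$ and $\zeta_0'(y)$ be as before the directions at $z$ and $y$
of the $g$-geodesic joining them. The quantity
\[
 \alpha(y)=|\zeta_0'(y)-\xi_y|
\]
measures the angle at which this geodesic meets $\Gamma$. Since
$|y-z|\ge\lambda\gg s$, \eqref{Lambda} shows that \eqref{meet} has a unique
solution $(\zeta_s'(y),\zeta_s(y))\in\bbC^2$. With a dot denoting the
derivative along $\Gamma$, we have
\begin{equation}\label{est}
 |\zeta_s-\zeta_0|+|\zeta_s'-\zeta_0'|\lesssim\frac s\lambda,\qquad
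 |\dot\zeta_s-\dot\zeta_0|\lesssim\frac s{\lambda^2},\qquad
 |\dot\zeta_0|\lesssim\frac\alpha\lambda .
\end{equation}
Indeed, the first bound follows as in \eqref{shift}. For the second, use
$\dot a=-(d_a\Lambda)^{-1}\dot b_y(a)$. Between the parameters $0$ and $s$,
the differential $d_a\Lambda$ at the zero changes by $O(s)$ and $\dot b_y(a)$
changes by $O(s/\lambda)$, while $(d_a\Lambda)^{-1}=O(1/\lambda)$. For the
third, regard $\zeta_0$ as a function of $y$ in the plane. Its differential is
$O(1/\lambda)$, and its kernel is the direction $\zeta_0'$.

For $\zeta\in\bbD$, define a linear form on $\bbC^2$ by
\[
 \ell_\zeta(X)=\frac{\det(X,\pa_\zeta\beta^*)}
 {\det(\pa_z\beta^*,\pa_\zeta\beta^*)},
\]
the derivatives being taken at $(z,\zeta)$. The denominator is $-1+o(1)$, so
$\ell_\zeta$ is holomorphic in $\zeta$ and bounded in $\cC^1$. Finally, for
integers $j\ge0$, set
\[
 E=\beta^*(y,S_y\zeta')-\beta(y,\zeta')-\beta^*(z,\zeta)+\beta(z,\zeta),
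 \qquad w_j(y,\zeta',\zeta)=\zeta^j\ell_\zeta(E).
\]

\begin{lemma}\label{exact}
For all $j\ge0$,
\[
 \int_{\Gamma\cap\{x\le\re z-s\}}w_j(y,\zeta_s',\zeta_s)\,d\zeta_s=0 .
\]
\end{lemma}
\begin{proof}
Let $G$ be a small connected neighborhood of the compact path
$\{c(z,s'):s\le s'\le2\}$. We check the hypotheses of lemma~\ref{moment},
using lemma~\ref{trans} and compactness. By (iii), the point $c(z,2)$ is not
in the image of $\Phi$. By (iv), we have $|\zeta'-\xi_y|\gtrsim s\gg\sqrt m$
on $\cY$, so $w_j$ is defined there.

By (i) and (iii), the set $\cY$ contains no point with $|\zeta|=1$ and no
point over the ends of $\Gamma$. By (ii), at a point of $\pa\cY$, the geodesic
tangent to $(y,\zeta')$ is as close as we wish to a vertical line $x=x_1$ with
$0\le x_1\le1-\lambda$. It crosses each of $\Gamma_\pm$ once. Exchanging the
two crossings and keeping $\zeta$ fixed defines an involution of $\pa\cY$. It
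preserves $\Phi$ because $\beta$ is invariant, and it preserves $w_j$ by (H).
It reverses the orientation because the geodesic enters $T$ at one crossing
and leaves $T$ at the other. So lemma~\ref{moment} applies.

For $c$ near $c(z,s)$ and $y\in\Gamma$, the equation
$\beta(y,\zeta')-\beta(z,\zeta)=c$ has a unique solution in $\bbC^2$, which is
$\cC^1$ in $(y,c)$. By Fubini's theorem, for almost every such $c$, the
integral of $w_j\,d\zeta$ over the set of $y$ for which this solution lies in
$\bbD\times\bbD$ is zero. At $c=c(z,s)$, lemma~\ref{trans} shows that the
solution is in the interior of $\bbD\times\bbD$ if $\re y<\re z-s$, and is
outside $\bbD\times\bbD$ if $\re y>\re z-s$. We conclude by dominated
convergence.
\end{proof}

We now want to replace $s$ by $0$. Since $\Gamma$ need not be convex,
geodesics through $z$ can be tangent to it, and Snell's law is singular there.
We deal with this by choosing $z$ well. Let
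\[
 Y_z=\{y\in\Gamma:\alpha(y)<\alpha_0\}.
\]
For fixed $y$, the points $z\in T$ with $y\in Y_z$ lie in two sectors of angle
$O(\alpha_0)$. Hence the length $|Y_z|$ satisfies
$\int_T|Y_z|\,dx\,dt\le C_0\alpha_0$ for some constant $C_0$. Call $z$
\textbf{good} if its distance to $\pa T$ is at least $\lambda$ and
$|Y_z|\le C_0\alpha_0/\lambda^2$. Every disk of radius $\lambda$ in $T$ at
distance at least $\lambda$ from $\pa T$ contains a good point. So every point
of $T$ is within $O(\lambda)$ of a good point.

Let $\Gamma_z=\{y\in\Gamma\setminus Y_z:\re y\le\re z\}$. For $y\in\Gamma_z$,
let $\gamma$ be the $g$-geodesic through $y$ and $z$, and let $\gamma^*$ be
the $g^*$-geodesic tangent to $(y,S_y\zeta_0')$. Denote by $z+q(y)$ the point
where $\gamma^*$ meets the Euclidean normal line to $\gamma$ at $z$. By
\eqref{snell} and the smooth dependence of geodesics on their data,
\begin{equation}\label{real}
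 q\la m/\alpha,\qquad q=-\zeta_0\,\bar q .
\end{equation}
The direction of $\gamma^*$ at $z+q$ is also within $\la m/\alpha$ of
$\zeta_0$.

\begin{lemma}\label{approx}
If $z$ is good, then, uniformly in $j\ge0$,
\[
 \int_{\Gamma_z}q\,\zeta_0^j\,d\zeta_0\la(j+1)\,m^{17/16}.
\]
\end{lemma}
\begin{proof}
By \eqref{snell} and \eqref{close}, we have $E\la m/|\zeta'-\xi_y|$, and the
first derivatives of $E$ in $(\zeta',\zeta)$ are $\la m/|\zeta'-\xi_y|^2$. We
modify the integral of lemma~\ref{exact} in three steps.

First, we remove $Y_z$. On the domain of integration, lemma~\ref{trans}(iv)
gives $w_j\la m/(\alpha+s)$, while \eqref{est} gives
$|\dot\zeta_s|\lesssim(\alpha+s)/\lambda^2$. The error is thus
\[
 \la m|Y_z|/\lambda^2\lesssim m\alpha_0/\lambda^4=m^{17/16}.
\]
Second, we replace $(\zeta_s',\zeta_s)$ by $(\zeta_0',\zeta_0)$. Since now
$\alpha\ge\alpha_0\gg s/\lambda$, the quantity $|\zeta'-\xi_y|$ is comparable
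to $\alpha$ on the segment from $\zeta_0'$ to $\zeta_s'$. By \eqref{est}, the
error is
\[
 \la(j+1)\sup_{\alpha\ge\alpha_0}
 \Bigl(\frac m{\alpha^2}\cdot\frac s\lambda\cdot\frac\alpha\lambda
 +\frac m\alpha\cdot\frac s{\lambda^2}\Bigr)
 \lesssim(j+1)\frac{m\alpha_0}{\lambda^2}.
\]
Third, we add the part of $\Gamma_z$ where $x>\re z-s$. Its length is $O(s)$,
so this costs $\la ms/\lambda$. Altogether,
\[
 \int_{\Gamma_z}w_j(y,\zeta_0',\zeta_0)\,d\zeta_0\la(j+1)\,m^{17/16}.
\]

Since $\beta(y,\zeta_0')=\beta(z,\zeta_0)$, here
$E=\beta^*(y,S_y\zeta_0')-\beta^*(z,\zeta_0)$. The first term can be evaluated
at any point of $\gamma^*$, in particular at $z+q$. At $(z,\zeta_0)$, the form
$\ell_{\zeta_0}$ takes the values $1$ on $\pa_z\beta^*$ and $0$ on
$\pa_\zeta\beta^*$. By \eqref{L}, it takes the value $-\zeta_0$ on
$\pa_{\bar z}\beta^*$. Taylor's formula and \eqref{real} then give
\[
 \ell_{\zeta_0}(E)-2q=\ell_{\zeta_0}(E)-(q-\zeta_0\bar q)\la m^2/\alpha^2 .
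\]
This remainder contributes $\la m^2/(\alpha_0\lambda)$ to the integral, which
is negligible.
\end{proof}

Let $J_\pm\subset\bbS^1$ be fixed small closed arcs centered at $\pm i$. For
any $z\in T$ and $\zeta\in J_\pm$, follow the $g$-geodesic tangent to
$(z,\zeta)$ to the left. It is steeper than both sides, so it reaches
$\Gamma_\mp$ at a single point $y$, with an angle bounded below. If $z$ is an
interior point, this half geodesic meets $\Gamma$ nowhere else. Let
$Q(z,\zeta)$ be the displacement $q(y)$ defined as above. Then $Q$ is smooth
on $T\times J_\pm$, and $Q$ and all its derivatives are $\la m$. Moreover,
\begin{equation}\label{null}
 Q(z,\zeta)=0\qquad\text{if $\zeta$ is a null direction at $z$},
\end{equation}
because $S_y$ fixes the null directions and the two metrics have the same null
geodesics. Let $J\subset J_+$ be a smaller closed arc centered at $i$.

\begin{lemma}\label{Qsmall}
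We have $\|Q\|_{\cC^2(T\times J)}\la m^{65/64}$.
\end{lemma}
\begin{proof}
Let $z$ be good. For $\zeta\in\bbS^1$, put
\[
 \nu(\zeta)=\sum_{y\in\Gamma_z,\ \zeta_0(y)=\zeta}\pm q(y),
\]
where the sign is $+$ if $\zeta_0$ preserves the orientation at $y$. This is
an integrable function, with $\|\nu\|_{L^1}\la m/\lambda$. Let
$\sum\nu_j\zeta^j$ be its Fourier series. Lemma~\ref{approx} says that
$\nu_j\la|j|\,m^{17/16}$ for $j\le-1$. By \eqref{real}, we have
$\nu=-\zeta\bar\nu$, that is, $\nu_j=-\bar\nu_{1-j}$. The same bound therefore
holds for $j\ge2$, and
\[
 \|\nu-(\nu_0-\zeta\bar\nu_0)\|_{H^{-2}(\bbS^1)}\la m^{17/16}.
\]
On each arc $J_\pm$, the function $\nu$ equals $Q(z,\cdot)$ up to a constant
sign. Multiplying by a cutoff and applying lemma~\ref{interp}, we get
\[
 \pm Q(z,\zeta)-(\nu_0-\zeta\bar\nu_0)\la m^{17/16}
\]
on any fixed smaller arcs. The two null directions at $z$ are $\pm i+o(1)$.
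Evaluating at both and using \eqref{null}, we find $\nu_0\la m^{17/16}$. Hence
$Q(z,\cdot)\la m^{17/16}$ on $J$.

Every point of $T$ is within $O(\lambda)$ of a good point, and $dQ\la m$. Thus
$Q\la m\lambda=m^{65/64}$ on $T\times J$. Lemma~\ref{interp} gives the same
bound for the derivatives.
\end{proof}

\begin{proof}[Proof of proposition~\ref{local}]
Let $\gamma$ be a short $g$-geodesic in the interior of $T$, parametrized by
Euclidean arc length, whose direction $\zeta$ stays in $J$. By the definition
of $Q$, the curve $\gamma+Q(\gamma,\zeta)$ is a reparametrized $g^*$-geodesic.
By lemma~\ref{Qsmall}, the curve $\gamma$ therefore satisfies the equation of
such geodesics up to a small error. That is,
\[
 \det(\nabla^{g^*}_{\dot\gamma}\dot\gamma,\dot\gamma)
 =-\tfrac12\,g(\dot\gamma,\dot\gamma)
 \det(\operatorname{grad}_g\log n,\dot\gamma)\la m^{65/64}.
\]
Using two fixed directions in the interior of $J$, both different from $i$, we
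obtain $dn\la m^{65/64}$ on $T$. Since $n(0)=1$, this gives $m\la m^{65/64}$.
This is impossible for positive numbers $m$ tending to $0$.
\end{proof}

\subsection*{Proof of Theorem~\ref{main}}

We return to the setting of section~\ref{le.0}, where $g^*=ng$. Suppose that
the support $K$ of $n-1$ in $M$ is not empty. Let $\gamma_0$ be given by
lemma~\ref{exposed}, and let $z_0$ be the point where it meets $K$. Take
Gaussian coordinates $(x,t)$ centered at $z_0$, based on a spacelike curve
orthogonal to $\gamma_0$. Then $g=dx^2-dt^2$ at $z_0$, the vertical lines are
geodesics, and $\gamma_0$ is the line $x=0$. We may assume that $x>0$ on
$K\setminus\{z_0\}$ in the closed coordinate patch.

For small $\delta>0$, we define a triangle $T\subset M$ which is a
neighborhood of $z_0$ in $M$. If $z_0$ is a corner, then near $z_0$ the
surface $M$ lies on one side of $\gamma_0$. This is the side $x\ge0$, because
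$K$ has no isolated point. We let $T$ be the part of $M$ in the patch where
$x\le\delta$.

If $z_0$ is not a corner, choose $\delta'\in(0,\delta^2)$ so small that, in
the patch, $K\cap\{x\le\delta'\}$ lies within $\delta^2$ of $z_0$. The
triangle will have its vertex on $x=-\delta$ and its base on $x=\delta'$. If
$z_0$ is an interior point, its two other sides are the segments of slopes
$\pm1/2$ issued from $(-\delta,0)$. If $z_0\in\pa M$, one side is the part of
$\pa M$ where $-\delta\le x\le\delta'$. The other is a spacelike segment of
fixed slope which enters $M$ transversally at the vertex.

In all cases, $n=1$ at the vertex. Move the vertex to $0$, dilate the
coordinates so that $T$ has width $1$, and multiply both metrics by the
corresponding constant. Then \eqref{setup} and the assumptions following it
hold as $\delta\to0$.

It remains to check (H). Let $\gamma$ be a geodesic as in (H), extended across
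$M$. It is close to $\gamma_0$, so it has $0<u'<\kappa$ and does not meet $K$
outside the patch. We may assume that $y_-\ne y_+$. Let $\gamma^*$ be given by
lemma~\ref{scat}. If $y_-\in\pa_-M$, that lemma says that $\gamma^*$ is
tangent to $(y_-,S_{y_-}\zeta_-)$. Otherwise, by the choice of $\delta'$, the
closed arc of $\gamma$ from $\pa_-M$ to $y_-$ misses $K$. Then $\gamma^*$ has
the same initial vector as $\gamma$ and contains this arc, and $S_{y_-}$ is
the identity. The conclusion is therefore the same. The same argument applies
at $y_+$. Finally, the arc of $\gamma^*$ from $y_-$ to $y_+$ lies in the
causal diamond of these two points, which is contained in $B_{20}$ after
rescaling. This proves (H).

By proposition~\ref{local}, $n=1$ on $T$ for small $\delta$. This contradicts
$z_0\in K$. Hence $n=1$ on $M$, and the two diffeomorphisms of
lemma~\ref{conf} combine to give the required isometry. \qed

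\end{document}
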